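\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\F{{\mathbb F}}
\newcommand\p{{\mathbb P}}
\newcommand\pid{\mathfrak{p}}
\newcommand\dpid{\delta_{\mathfrak{p}}}
\newcommand\Nm{\mathrm{N}}

\title[Sharp bounds for finite orbits]{Asymptotically sharp bounds for finite orbits of rational functions in terms of good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37P05, 37P35 (primary), 11J68 (secondary)}

\begin{document}

\begin{abstract}
Let $\phi$ be a rational function of any degree over a global field, with good reduction outside $s$ places, and let $q$ be the least norm of a prime outside these places. We prove that a finite orbit of rational points ending in a cycle of length $n$ has at most $q+O(s+n\sqrt s\,(\log 2s)^{5/2})$ elements, with an absolute constant. Over $\Q$ it follows that, for each period up to about $\sqrt s$, the longest such orbit has $s\log s+s\log\log s+O(s)$ elements. We also show that no bound independent of the degree exists on the projective plane.
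\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global field and $\phi\colon\p_1\to\p_1$ a rational function over $K$. A point $P$ is \emph{preperiodic} if its orbit $O_\phi(P)=\{\phi^j(P)\mid j\ge0\}$ is finite. The orbit then consists of a \emph{tail} of $t$ non-periodic points followed by a cycle of $n$ points. We call $t$ the \emph{preperiod} and $n$ the \emph{period} of $P$.

The Uniform Boundedness Conjecture of Morton and Silverman \cite{MS1} predicts a bound for the number of rational preperiodic points in terms of the degrees of $\phi$ and of $K$; see \cite{Zh} for a recent unconditional case. Such a bound must grow with $\deg\phi$, because every finite orbit can be interpolated by a polynomial. Interpolation creates primes of bad reduction, however. So a second question arises, which the conjecture leaves open: how long can a finite orbit be if the degree is arbitrary and only the number of bad primes is given?

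Recall that $\phi$ has \emph{good reduction} at a prime $\pid$ if it can be written with two $\pid$-integral forms whose resultant is a $\pid$-unit. Let $S$ be a finite set of places containing the archimedean ones and those of bad reduction. Over number fields, Morton and Silverman \cite{MS1} bounded the period in terms of $|S|$, and Canci \cite{C} bounded the whole orbit. Canci and Paladino \cite{CP} improved his bound and extended it to all global fields. These orbit bounds, like the later ones in \cite{CTV}, rest on $S$-unit equations, following Narkiewicz \cite{N}, and they are exponential in $|S|$. For instance the bound of \cite{CP} for number fields exceeds $2^{16|S|-8}$. Bounds of order $|S|\log|S|$ are due to Benedetto \cite{B} for polynomials and to Yap \cite{Y} for rational functions, but their constants depend on the degree.

Our main result is a bound independent of the degree, whose main term is exact.

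\begin{theorem}\label{main}
There is an absolute, effectively computable constant $C$ with the following property. Let $K$ be a global field. Let $S$ be a set of $s\ge1$ places of $K$, containing the archimedean ones, and let $q$ be the least norm of a prime outside $S$. Let $\phi$ be an endomorphism of $\p_1$ over $K$ with good reduction outside $S$. If $P\in\p_1(K)$ is preperiodic with period $n$, then
\[
|O_\phi(P)|\le q+C\left(s+n\sqrt s\,(\log 2s)^{5/2}\right).
\]
\end{theorem}

The field enters only through $q$ and $s$. Over $\Q$ the term $q$ is attained, and we obtain the first two terms of the extremal function.

\begin{corollary}\label{asym}
Let $M(s,n)$ be the largest size of a finite orbit of period $n$ in $\p_1(\Q)$, among all rational functions over $\Q$ with at most $s-1$ primes of bad reduction. Then, as $s\to\infty$,
\[
M(s,n)=s\log s+s\log\log s+O(s)
\]
uniformly for $n\le\sqrt s/(\log 2s)^{5/2}$.
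\end{corollary}

We expect the preperiod to be $O_K(s\log 2s)$ for every period, but we have not been able to prove this. For arbitrary periods we have the next statement. Its second part gives the expected order whenever the bad primes are bounded by a fixed power of $s$.

\begin{corollary}\label{allper}
In the situation of Theorem \ref{main}, let $t$ be the preperiod of $P$.
\begin{itemize}
\item[(i)] We have $t\ll_K s^{3/2}(\log 2s)^{7/2}$.
\item[(ii)] Suppose that $K$ is a number field for which the $abc$ conjecture holds, and let $\mathfrak N$ be the product of the norms of the primes in $S$. Then $t\ll_K 1+\log\mathfrak N$. Over $\Q$ this order of magnitude is attained.
\end{itemize}
\end{corollary}

A proof of the $abc$ conjecture has just been announced \cite{OA}. We keep it as a hypothesis in (ii), and use it nowhere else.

On $\p_N$, good reduction still bounds the periods over a number field \cite{H}. One could therefore hope to extend the theorems of Canci--Paladino and Benedetto to higher dimension. This fails already for polynomial maps of the plane.

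\begin{theorem}\label{plane}
\begin{itemize}
\item[(i)] For every $t\ge2$ there is an endomorphism of $\p_2$ over $\Q$, with good reduction at every prime, having a rational point of preperiod $t$ and period $1$.
\item[(ii)] Let $k_0$ be any field, and consider the non-isotrivial quadratic endomorphism of $\p_2$ given by $f(x,y)=(y^2-T^2x,\ x^2-x)$. For every $t\ge1$ there is a finite extension of $k_0(T)$, with constant field $k_0$, over which $f$ has good reduction outside one place and has a rational point of preperiod $t$.
\end{itemize}
\end{theorem}

The proof of Theorem \ref{main} does not use unit equations. As in \cite{C,CP}, we start from the divisibility properties of Morton and Silverman \cite{MS}. After $q$ steps the tail is congruent to the cycle modulo the smallest good prime, and the order of this congruence at least doubles in each period. Hence suitable points of the tail cannot satisfy a multilinear equation with small integer coefficients. On the other hand, if $s$ is small we can construct such an equation. The construction follows Roth \cite{R}, with the law of large numbers applied to filtrations at several places as in Faltings and W\"ustholz \cite{FW}. We let the auxiliary polynomial depend on how the points cluster at every place. This avoids any division into approximation classes, and with it the exponential dependence on $s$. A version of Runge's method (see \cite{BG}) makes the relevant heights comparable.

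Section \ref{prel} describes the reduction of a tail. Section \ref{aux} constructs the auxiliary polynomial. The theorems and corollaries are proved in Section \ref{proofs}.

\section{Preliminaries}\label{prel}

We keep the notation of Theorem \ref{main}, and $t$ denotes the preperiod of $P$. Constants implied by $\ll$ and $O(\cdot)$ are absolute and effective, unless a subscript indicates otherwise.

\subsection{Heights of cross-ratios}
For each place $v$ we fix an absolute value $|\cdot|_v$ and a weight $n_v$. At a prime $\pid$ we take $|x|_\pid=(\Nm\pid)^{-v_\pid(x)}$ and $n_\pid=1$. At an archimedean place we take the usual absolute value and $n_v=[K_v:\mathbb R]$. Put $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise. The product formula holds with these weights, and $\sum_v n_v\epsilon_v\le2s$. We use the height $h(x)=\sum_vn_v\log^+|x|_v$ and the corresponding height on projective spaces.

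Given points $x_i\in\p_1(K)$ with chosen homogeneous coordinates, let $[ij]$ be the determinant of $x_i$ and $x_j$. For four distinct points put
\[
h(x_1,x_2,x_3,x_4)=h\big([12][34]:[13][24]:[14][23]\big).
\]
This is symmetric and invariant under $\mathrm{PGL}_2(K)$. It satisfies
\begin{equation}\label{easy}
h(z)\le h(\infty,0,1,z),\qquad h(x_1,x_2,x_3,x_4)\le\sum_ih(x_i)+O(s).
\end{equation}
For a finite set $Y\subset\p_1(K)$, let $H(Y)$ be the maximum and $\overline H(Y)$ the average of this height over the four-element subsets of $Y$.

\subsection{Reduction of tails}
Let $\dpid(x_1,x_2)=v_\pid([12])$, computed with coprime $\pid$-integral coordinates. By \cite[Propositions 5.1 and 5.2]{MS}, we have $\dpid(x,z)\ge\min\{\dpid(x,y),\dpid(y,z)\}$, and $\dpid(\phi(x),\phi(y))\ge\dpid(x,y)$ for $\pid\notin S$.

Write $P_j=\phi^j(P)$, and let $Q_j$ be the periodic point $P_{j+nr}$, for $r$ large. For $\pid\notin S$ and $0\le j<t$ put $g_\pid(j)=\dpid(P_j,Q_j)$. The next lemma refines \cite[Lemma 4.1]{CP}.

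\begin{lemma}\label{local}
Let $\pid\notin S$.
\begin{itemize}
\item[(a)] The function $g_\pid$ is non-decreasing, and $g_\pid(j+n)\ge2g_\pid(j)$ if $j+n<t$.
\item[(b)] If $g_\pid(j)>0$ for some $j$, then $Q_0,\dots,Q_{n-1}$ are distinct modulo $\pid$.
\item[(c)] If $j<t$ and the reduction of $P_j$ is periodic, then $g_\pid(j)>0$. This holds whenever $\Nm\pid\le j<t$.
\item[(d)] For $i<j<t$ we have $\dpid(P_i,P_j)=g_\pid(i)$ if $n\mid j-i$, and $\dpid(P_i,P_j)=0$ otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
The function $g_\pid$ is non-decreasing because $\phi$ does not decrease $\dpid$. Suppose that $g_\pid(j)>0$. Choose a coordinate $z$ over the local ring with $z(Q_j)=0$. On the residue class of $0$, the map $\psi=\phi^n$ is a power series with integral coefficients and $\psi(0)=0$. Let $j'$ be the largest index below $t$ with $j'\equiv j\pmod n$, and put $w=z(P_{j'})$. Then $w\ne0$, $\psi(w)=0$ and $v_\pid(w)\ge g_\pid(j)$. Therefore
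\[
\psi(z)=z(z-w)u(z),
\]
where $u$ has coefficients in the completed local ring. Evaluating at $P_j$ gives (a).

The formula also shows that $v_\pid(\psi(z))>v_\pid(z)$ for $z\ne0$ in this residue class. So $Q_j$ is the only periodic point in its class. If two points of the cycle were congruent, a suitable iterate would send them to $Q_j$ and to another point of that class. This proves (b).

If the reduction of $P_j$ has period $e$, then $P_j\equiv P_{j+nre}=Q_j$ for large $r$. The reduced line has $\Nm\pid+1$ rational points, so the reduction of $P_j$ is periodic for $j\ge\Nm\pid$. This proves (c).

If $\dpid(P_i,P_j)>0$, then (c) gives $Q_i\equiv P_i\equiv P_j\equiv Q_j$. Thus $g_\pid(i)>0$, and $n\mid j-i$ by (b). Conversely, if $g_\pid(i)>0$ and $n\mid j-i$, then $Q_i=Q_j$ and $g_\pid(j)>g_\pid(i)$. Hence $\dpid(P_i,P_j)=g_\pid(i)$.
\end{proof}

\subsection{An array of tail points}\label{array}
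Fix a prime $\pid_0\notin S$ of norm $q$. Let $m\ge8$ and $1\le n'\le n$ be integers, and put $N=mn'$. Until the end of the proof of Proposition \ref{rows} we assume that
\begin{equation}\label{hyp}
N\ge C_0s,\qquad t\ge j_0+mn,\quad\text{where } j_0=q+n\lceil4\log_2N\rceil .
\end{equation}
Here $C_0$ is a sufficiently large absolute constant. Consider the set of $N$ tail points
\[
X=\{P_{j_0+an+b}\mid 0\le a<m,\ 0\le b<n'\}.
\]
We call $a$ the \emph{row} and $b$ the \emph{column} of a point. Of two points in the same column, the one with the larger row is called \emph{deeper}. By Lemma \ref{local},
\begin{equation}\label{deep}
g_{\pid_0}(j)\ge N^4\quad\text{for all }P_j\in X.
\end{equation}

If $P_{j_1},\dots,P_{j_4}$ lie in one column and $j_1<\dots<j_4$, then $[12][34]/[13][24]$ has valuation $g_{\pid_0}(j_3)-g_{\pid_0}(j_2)\ge N^4$ at $\pid_0$. It follows that
\begin{equation}\label{large}
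H(Y)\ge N^4\log2\quad\text{for every }Y\subset X\text{ with }|Y|\ge N/2.
\end{equation}

We say that $Z\subset X$ is \emph{lacunary} if it meets at most two columns, and $|i-j|\ge n$ for all distinct $P_i,P_j\in Z$. We order such a set by listing one column by decreasing rows, and then the other by increasing rows. Let $x_1,\dots,x_4\in Z$ be in this order. By Lemma \ref{local}(d), for every $\pid\notin S$,
\begin{equation}\label{four}
|[12][34]|_\pid\le|[13][24]|_\pid=|[14][23]|_\pid .
\end{equation}

\section{Bound for the average height of a lacunary set}\label{aux}

In this section we show that the average cross-ratio of a large lacunary set has much smaller height than the largest one.

\begin{proposition}\label{roth}
There is an absolute constant $k_1$ such that every lacunary set $Z\subset X$ of even cardinality $k\ge k_1$ satisfies
\[
\overline H(Z)\ll\frac{s(\log N)^2}{k^2}\,H(Z)+N^3 .
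\]
\end{proposition}

Call a partition $\pi$ of $\{1,\dots,k\}$ \emph{balanced} if all its classes have at most $k/2$ elements. Let $\sigma(\pi)$ be the number of indices lying in classes with at least two elements. Put
\[
c(\pi)=\frac1{k-1}\sum_{I\in\pi}\binom{|I|}2\le\frac{\sigma(\pi)^2}k .
\]
Let $L_\pi$ be the linear space defined by $z_i=z_j$ for $i,j$ in the same class. A polynomial in $z_1,\dots,z_k$ is \emph{multilinear} if it has degree at most one in each variable.

\begin{lemma}\label{count}
There is an absolute constant $\gamma>0$ with the following property. If $k$ is large and $\pi$ is balanced, then there is a system of at most $2^ke^{-\gamma\sigma(\pi)}$ homogeneous linear equations on the coefficients of a multilinear polynomial over $\Q$, which forces it to vanish to order at least $1.1\,c(\pi)$ along $L_\pi$. The equations have integer coefficients of size $e^{O(k)}$.
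\end{lemma}

\begin{proof}
A multilinear polynomial in $b$ variables vanishes to order greater than $j$ along the diagonal if its partial derivatives of order at most $j$ vanish there. This amounts to at most $(b+1)\sum_{i\le j}\binom bi$ conditions, which is $o(2^b)$ for $j\le0.45\,b$. So we can fix $b$, and a basis of the multilinear polynomials in $b$ variables, whose average order along the diagonal is at least $0.4\,b$. In two variables we use the basis $1,z_1,z_1z_2,z_1-z_2$, whose average order is $1/4$.

In each class of size at least $8b$, cover at least $7/8$ of the indices by disjoint blocks of size $b$. In each smaller class of size at least $2$, cover at least $2/3$ of the indices by disjoint pairs. Take the tensor product of the above bases over all blocks and pairs, using $1,z_i$ for the remaining indices.

The order along $L_\pi$ of a random element of this basis is at least a sum of at most $\sigma(\pi)$ independent variables with values in $[0,b]$. The mean of the sum is at least $0.35$ for each index in a large class, plus $1/12$ for each index in a small class of size at least $2$. The corresponding contributions to $c(\pi)$ are at most $1/4$ and $4b/(k-1)$. So for large $k$ the mean is at least $1.1\,c(\pi)+\sigma(\pi)/20$. By Hoeffding's inequality, the proportion of basis elements of order less than $1.1\,c(\pi)$ is at most $\exp(-\sigma(\pi)/(200b^2))$.

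We require the coordinates along these elements to vanish. The change of basis is a tensor product of at most $k$ matrices from a fixed finite list, which gives the bound on the coefficients.
\end{proof}

Next we attach balanced partitions to each place.

\begin{lemma}\label{coord}
For each place $v$ there is a coordinate on $\p_1$ over $\overline{K_v}$ in which the points of $Z$ are numbers $z_1,\dots,z_k$ with $|z_i|_v\le1$, and every set of more than $k/2$ of them has diameter at least $(6k)^{-\epsilon_v}$.
\end{lemma}

\begin{proof}
Start with a coordinate in which the points $y_1,\dots,y_k$ are finite. Consider the closed discs centred at some $y_i$ that contain more than $k/2$ of the points. After an affine change, we may assume that the unit disc is one of minimal radius among them. Put $\theta=k^{-\epsilon_v}$. Choose $a$ in the unit disc with $|y_i-a|_v\ge\theta$ for all $i$, and set $z_i=\theta/(y_i-a)$.

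A set of more than $k/2$ points contains some $y_i$ in the unit disc. By minimality it also contains some $y_j$ with $|y_i-y_j|_v\ge1$. Then $|y_i-a|_v\le2^{\epsilon_v}$ and $|y_j-a|_v\le3^{\epsilon_v}|y_i-y_j|_v$. Thus $|z_i-z_j|_v\ge6^{-\epsilon_v}\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{roth}]
Number the points of $Z$ in the order of Subsection \ref{array}. At each place $v$ use the coordinate of Lemma \ref{coord}, and put $\rho_v=(6k^2)^{-\epsilon_v}$. For $\tau>0$, let $\pi_v(\tau)$ be the partition generated by the relation $|z_i-z_j|_v\le\rho_ve^{-\tau}$. It is balanced by Lemma \ref{coord}. Let $\tau_v(i,j)\ge0$ be the length of the interval of those $\tau$ for which $i$ and $j$ are in the same class. Then
\begin{equation}\label{dist}
\rho_v\,e^{-\tau_v(i,j)}\le|z_i-z_j|_v\le2^{\epsilon_v}e^{-\tau_v(i,j)} .
\end{equation}
Put
\[
E=\sum_vn_v\int_0^\infty c(\pi_v(\tau))\,d\tau=\frac1{k-1}\sum_vn_v\sum_{i<j}\tau_v(i,j).
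\]
By \eqref{dist} and the product formula, the height of the four points $i,j,i',j'$ is at most $\sum_vn_v(\tau_v(i,j)+\tau_v(i',j'))+O(s\log k)$. Averaging gives
\begin{equation}\label{avg}
\overline H(Z)\le4E/k+O(s\log k).
\end{equation}

\emph{Step 1: the partitions that occur.} Let $\ell_v=\max_{i\ne j}\tau_v(i,j)$. We claim that at most $3N^2$ partitions occur as $v$ and $\tau$ vary, and that
\begin{equation}\label{length}
\sum_vn_v\ell_v\le(s+1)H(Z)+O(s\log k).
\end{equation}

A place $v\in S$ gives at most $k$ partitions, since they are nested. Choose $i,j$ with $\tau_v(i,j)=\ell_v$. If $\ell_v>0$, the partitions being balanced, there are two further indices $i',j'$ with $\tau_v(i,i')=\tau_v(j,j')=0$. Applying \eqref{dist} to the cross-ratio $[ii'][jj']/[ij][i'j']$ gives $n_v\ell_v\le H(Z)+O(\log k)$.

Now let $v\notin S$, and let $I$ be a class of $\pi_v(\tau)$ with at least two elements. For distinct $i,j\in I$ and distinct $i',j'\notin I$, the ultrametric inequality gives $|[ij][i'j']|_v<|[ii'][jj']|_v$. By \eqref{four}, the indices $i,j$ both precede $i',j'$ or both follow them. So $I$ is an initial or a final segment of $\{1,\dots,k\}$. All places outside $S$ together therefore give at most $k^2$ partitions. Moreover $\tau_v(1,k)=\tau_v(2,k-1)=0$, and so
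\[
\ell_v\le\tau_v(1,2)+\tau_v(k-1,k)=\log\left|\frac{[1,k]\,[2,k-1]}{[1,2]\,[k-1,k]}\right|_v .
\]
The sum of these terms over $v\notin S$ is at most $H(Z)$. This proves the claim.

\emph{Step 2: the auxiliary polynomial.} Consider the products $\prod(z_i-z_j)$, taken over the pairs of a non-crossing perfect matching of $\{1,\dots,k\}$. They are linearly independent, because their lexicographically leading monomials are distinct. Their number is a Catalan number, at least $2^k/k^2$.

Choose $\Lambda\ll\log N$ with $3N^2e^{-\gamma\Lambda}\le1/(2k^2)$. Put $\mu(\pi)=1.1\,c(\pi)$ if $\sigma(\pi)\ge\Lambda$, and $\mu(\pi)=0$ otherwise. On a linear combination of the above products, impose the equations of Lemma \ref{count} for every occurring partition with $\sigma(\pi)\ge\Lambda$. There are at most half as many equations as unknowns. By Siegel's lemma we get a non-zero multilinear $F\in\Z[z_1,\dots,z_k]$, with coefficients of size $e^{O(k)}$, that vanishes to order at least $\mu(\pi)$ along $L_\pi$ for every occurring $\pi$. We divide $F$ by its content, so that it is non-zero in every characteristic.

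The polynomial $F$ is a linear combination of products of differences in which each variable occurs once. Hence the value
\[
\Phi=\frac{F(z_1,\dots,z_k)^{k-1}}{\prod_{i<j}(z_i-z_j)}
\]
at the points of $Z$ does not depend on the coordinate on $\p_1$. In particular it belongs to $K$.

\emph{Step 3: non-vanishing.} Each column of $X$ has an associated periodic point $Q_j$. By Lemma \ref{local}(b), there is a coordinate over the local ring at $\pid_0$ in which the periodic point of one column of $Z$ is $0$, and that of the other column, if any, is $\infty$. In this coordinate each $P_j\in Z$ has valuation $\pm g_{\pid_0}(j)$.

Arrange these numbers $g_{\pid_0}(j)$ in increasing order. The first is at least $N^4$ by \eqref{deep}, and each is at least twice the previous one, because $Z$ is lacunary. So each exceeds the sum of all previous ones by at least $N^4$. It follows that the valuations of two distinct multilinear monomials differ by at least $N^4$. A coefficient of $F$ that is non-zero in $K$ has valuation between $0$ and $O(sk)=O(N^2)$. Thus the non-zero terms of $F$ have distinct valuations, and $\Phi\neq0$.

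\emph{Step 4: the product formula.} Fix $v$, and return to the coordinate of Lemma \ref{coord}. Take a minimal spanning tree on $\{1,\dots,k\}$ for the distances $|z_i-z_j|_v$. For an edge $e=\{i,j\}$ put $w_e=z_i-z_j$ and $\tau_e=\log^+(\rho_v/|w_e|_v)$. For every $\tau>0$, the classes of $\pi_v(\tau)$ are the components of the forest formed by the edges with $\tau_e\ge\tau$.

Being translation invariant, $F$ is a polynomial in the $w_e$. It has degree $k/2$, and the absolute values of its integer coefficients have sum $e^{O(k\log k)}$. By construction, every monomial $\prod w_e^{a_e}$ occurring in it satisfies
\[
\sum_{e:\ \tau_e\ge\tau}a_e\ge\mu(\pi_v(\tau))\qquad\text{for all }\tau>0.
\]
Integrate over $\tau$ and use $|w_e|_v\le2^{\epsilon_v}e^{-\tau_e}$. This gives
\[
\log|F(z_1,\dots,z_k)|_v\le-\int_0^\infty\mu(\pi_v(\tau))\,d\tau+O(\epsilon_vk\log k).
\]
With \eqref{dist} we obtain
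\[
\frac{\log|\Phi|_v}{k-1}\le\int_0^\infty(c-\mu)(\pi_v(\tau))\,d\tau+O(\epsilon_vk\log k).
\]

Let $E_0$ be the part of $E$ coming from the partitions with $\sigma(\pi)<\Lambda$. The product formula for $\Phi$ yields $0\le E_0-0.1\,(E-E_0)+O(sk\log k)$. Therefore
\[
E\le11E_0+O(sk\log k)\le\frac{11\Lambda^2}k\sum_vn_v\ell_v+O(sk\log k).
\]
Since $s,k\le N$, the proposition follows from \eqref{avg} and \eqref{length}.
\end{proof}

\section{Bound for the size of a finite orbit}\label{proofs}

To apply Proposition \ref{roth} we need a lacunary set whose average height is not much smaller than its maximal height. We first use Runge's method to show that half of $X$ controls the heights of all of $X$.

\begin{lemma}\label{runge}
If $Y\subset X$ and $|Y|\ge N/2$, then $H(X)\le N^2H(Y)$.
\end{lemma}

\begin{proof}
Let $x\in X\setminus Y$, and let $\xi$ be a coordinate over $K$ with $\xi(x)=\infty$. Divide $Y$ into three parts: the points outside the column of $x$, those in this column that are deeper than $x$, and the rest. Let $Y'$ be the largest part, so that $|Y'|\ge N/6\ge2s+3$.

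A single pair of points of $Y'$ realizes the diameter of $\xi(Y')$ at all primes outside $S$. Indeed, up to a constant depending on $\pid$, the valuation of $\xi(a)-\xi(b)$ is
\[
\dpid(a,b)-\dpid(a,x)-\dpid(b,x).
\]
We minimize this using Lemma \ref{local}(d). For the first two parts, $\dpid(a,x)$ does not depend on $a$. We take $a,b$ in different columns if possible, and otherwise a pair containing the least deep point. For the third part the expression equals $-\dpid(b,x)$, where $b$ is the deeper of the two points. We then take a pair containing the deepest point.

Choose also a pair realizing the diameter at each $v\in S$. Some $y\in Y'$ belongs to none of these $s+1$ pairs. So for every place $v$ there are $a,b\in Y'\setminus\{y\}$ with $|\xi(a)-\xi(y)|_v\le|\xi(a)-\xi(b)|_v$. Let $\zeta$ be the coordinate sending $y$ to $\infty$ and two other points of $Y'$ to $0$ and $1$. By invariance of the cross-ratio, the inequality becomes $|\zeta(b)-\zeta(x)|_v\le|\zeta(b)-\zeta(a)|_v$. Hence
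\[
|\zeta(x)|_v\le3^{\epsilon_v}\max_{a\in Y'\setminus\{y\}}|\zeta(a)|_v
\]
for all $v$, and $h(\zeta(x))\le NH(Y)+O(s)$.

Now fix a coordinate $z$ sending three points of $Y$ to $0,1,\infty$. The change of coordinate from $\zeta$ to $z$ has height $O(H(Y)+s)$. So $h(z(x))\ll NH(Y)+s$ for all $x\in X$. We conclude by \eqref{easy} and \eqref{large}, since $N$ is large.
\end{proof}

\begin{lemma}\label{homog}
Put $\eta=1/(8\log N)$. There is $Y\subset X$ with $|Y|\ge N/2$ such that, for every three-element set $T\subset Y$, at least $\eta|Y|$ points $y\in Y\setminus T$ satisfy $h(T,y)\ge H(Y)/10$.
\end{lemma}

\begin{proof}
Start with $Y=X$. If the condition fails for some $T$, delete the points $y$ with $h(T,y)\ge H(Y)/10$. Apply \eqref{easy} in a coordinate with $T=\{0,1,\infty\}$. The new set has maximal height at most $0.4\,H(Y)+O(s)$. By \eqref{large}, this is at most $H(Y)/2$ as long as $|Y|\ge N/2$.

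Suppose that this step could be performed $J=\lfloor2\log_2N\rfloor+1$ times. We would then reach a set with $|Y|\ge(1-\eta J)N\ge N/2$ and $H(Y)<H(X)/N^2$. This contradicts Lemma \ref{runge}.
\end{proof}

\begin{proposition}\label{rows}
Under the assumption \eqref{hyp}, we have $m\ll\sqrt s\,(\log N)^{5/2}$.
\end{proposition}

\begin{proof}
Take $Y$ as in Lemma \ref{homog} and put $H=H(Y)$. Let $k$ be the largest even integer not exceeding $\eta m/80$. We may assume that $k$ exceeds any given absolute constant, since otherwise $m\ll\log N$.

Choose a set $A$ of $k/2$ points of $Y$ in one column. For $y\in Y$, let $\omega(y)$ be the average of $h(T,y)$ over the three-element sets $T\subset A$, where $h(T,y)=0$ if $y\in T$. Then $0\le\omega\le H$, and the average of $\omega$ over $Y$ is at least $\eta H/10$. So at least $\eta N/40$ points of $Y$ satisfy $\omega(y)\ge\eta H/20$. Some column contains at least $\eta m/40\ge2k$ of them. At most $3k/2$ of these lie in a row equal or adjacent to a row of $A$. Choose a set $B$ of $k/2$ of the others.

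The set $Z=A\cup B$ is lacunary, and $H(Z)\le H$. At least a fifth of its four-element subsets have three points in $A$ and one in $B$. Hence $\overline H(Z)\gg H/\log N$. Proposition \ref{roth} gives
\[
\frac H{\log N}\ll\frac{s(\log N)^2}{k^2}\,H+N^3 .
\]
The last term is negligible by \eqref{large}. Thus $k^2\ll s(\log N)^3$, and $m\ll k\log N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $L=\log2s$. For a large absolute constant $C_1$, take
\[
n'=\min\{n,\lceil\sqrt s\,\rceil\},\qquad m=\left\lceil C_1\left(s/n'+\sqrt s\,L^{5/2}\right)\right\rceil .
\]
Then $N=mn'\ge C_1s$ and $\log N\ll L\log C_1$. If $C_1$ is large enough, the first condition in \eqref{hyp} holds and the conclusion of Proposition \ref{rows} fails. So the second condition in \eqref{hyp} fails, that is,
\[
t<q+n\left(m+\lceil4\log_2N\rceil\right)=q+O\left(s+n\sqrt s\,L^{5/2}\right).
\]
Since $|O_\phi(P)|=t+n$, the theorem follows.
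\end{proof}

\subsection{Proof of Corollary \ref{asym}}\label{lower}
Let $p_s$ be the $s$-th prime. A set of $s$ places of $\Q$ containing $\infty$ has $q\le p_s$. In the given range of $n$, Theorem \ref{main} therefore yields $M(s,n)\le p_s+O(s)$.

Conversely, let $S$ consist of $\infty$ and the primes below $p_s$. The differences of the numbers $1,\dots,p_s$ are $S$-units. So every map from this set to itself is induced by a polynomial of degree less than $p_s$ with $S$-integral coefficients. Adding $\prod_{i=1}^{p_s}(z-i)$ makes the polynomial monic, and hence of good reduction outside $S$. This gives orbits with $p_s$ elements and any period $n\le p_s$. Finally, $p_s=s\log s+s\log\log s+O(s)$ by the prime number theorem. \qed

\smallskip
The same construction works over $\F_p(T)$ with the polynomials of degree less than $r$, where $S$ consists of $\infty$ and the primes of degree less than $r$. There the orbit has $q=p^r$ elements and $s\ll q/r$. So the main term of Theorem \ref{main} is attained in positive characteristic too.

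\subsection{Proof of Corollary \ref{allper}}
(i) The prime number theorem for $K$ gives $q\ll_Ks\log2s$. If $t>q$, then $n\le q+1$ by Lemma \ref{local}(b) and (c). Now apply Theorem \ref{main}.

(ii) We have $s\ll_K1+\log\mathfrak N$ and $q\ll_K1+\log\mathfrak N$. So Theorem \ref{main} settles the case $n\le3$, and we may assume that $n,t\ge4$. By Lemma \ref{local}(d), the points $P_{t-1},\dots,P_{t-4}$ are distinct modulo every $\pid\notin S$. By Lemma \ref{local}(b) and (c), this remains true if $P_{t-1}$ is replaced by $Q_{t-1}$.

Send $P_{t-2},P_{t-3},P_{t-4}$ to $0,1,\infty$, and let $x$ and $y$ be the images of $P_{t-1}$ and $Q_{t-1}$. This change of coordinate preserves $\dpid$ for $\pid\notin S$. So $x$, $1-x$, $y$ and $1-y$ are $S$-units, and the $abc$ conjecture gives $h(x),h(y)\ll_K1+\log\mathfrak N$. By Lemma \ref{local}(c), the non-zero number $x-y$ is divisible by every prime outside $S$ of norm less than $t$. Therefore
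\[
\sum_{\Nm\pid<t}\log\Nm\pid\le\log\mathfrak N+h(x-y)\ll_K1+\log\mathfrak N .
\]
The left side is asymptotic to $t$, which proves the bound. The examples of Subsection \ref{lower} with $n=1$ have $t\sim\log\mathfrak N$. \qed

\subsection{Proof of Theorem \ref{plane}}
(i) Put $x_0=y_0=0$, and $x_j=(t!)^{t^{t-j}}$ for $1\le j\le t$. By the Chinese remainder theorem, choose a multiple $y_j$ of $x_j$ such that $y_j\equiv j\pmod p$ for every prime $p>t$ dividing $\prod_{a<b}(x_a-x_b)$. Put $R_j=(x_j,y_j)$. We claim that there is $G\in\Z[x,y]^2$ with $G(R_0)=R_0$ and $G(R_j)=R_{j-1}$ for $j\ge1$.

This asks whether two vectors lie in the image of the evaluation map $\Z[x,y]\to\Z^{t+1}$, so it can be checked one prime at a time. For $p>t$ the points $R_j$ are distinct modulo $p$, and the evaluation map is surjective at $p$. For $p\le t$ use the Lagrange polynomial
\[
\sum_{j=2}^tR_{j-1}\prod_{i\ne j}\frac{x-x_i}{x_j-x_i}.
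\]
The $x_i$ have distinct $p$-adic valuations. So the $j$-th denominator has valuation at most $t\,v_p(x_j)=v_p(x_{j-1})$, and the polynomial is $p$-integral. This proves the claim.

For large $a$, the map $G+\big(x^a\prod_j(x-x_j),\ y^a\prod_j(y-y_j)\big)$ takes the same values at the $R_j$, and its part of top degree is $(x^d,y^d)$. It therefore extends to an endomorphism of $\p_2$ with good reduction everywhere. The point $R_t$ has preperiod $t$ and period $1$.

(ii) The part of top degree of $f$ is $(y^2,x^2)$, so $f$ has good reduction away from $T=\infty$. The origin is fixed and has $-T^2$ as a multiplier, so $f$ is not isotrivial. The point $(x_1,y_1)=(1,T)$ maps to the origin. Choose successive preimages $(x_j,y_j)$, so that
\[
x_{j+1}^2-x_{j+1}=y_j,\qquad y_{j+1}^2=T^2x_{j+1}+x_j .
\]
Extend $\deg=-v_\infty$ to the algebraic closure. By induction, $\deg x_{j+1}=\frac12\deg y_j$ and $\deg y_{j+1}=1+\frac14\deg y_j$. Hence
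\[
\deg y_t=\frac{(4^t-1)/3}{4^{t-1}},
\]
and the numerator is odd. The field $k_0(T,x_t,y_t)$ has degree at most $4^{t-1}$ over $k_0(T)$, so it is totally ramified at infinity. It thus has one place above infinity, and its constant field is $k_0$. The point $(x_t,y_t)$ has preperiod $t$. \qed

\end{document}
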